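\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\la}{\lambda}
\newcommand{\e}{\varepsilon}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\A}{{\mathcal A}}
\newcommand{\PP}{{\mathcal P}}
\newcommand{\TT}{{\mathcal T}}
\newcommand{\one}{{\bf 1}}

\begin{document}

\title[The fourth moment of Hecke eigenfunctions]
{The fourth moment of Hecke eigenfunctions on compact arithmetic surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider the compact hyperbolic surface attached to a maximal order in an indefinite quaternion division algebra over $\Q$. We prove unconditionally that its $L^2$-normalized Hecke--Maass eigenfunctions are bounded in $L^4$, and that their fourth moments tend to the Gaussian value $3$. This gives the Iwaniec--Sarnak conjecture on these surfaces for $q\le4$, with no loss of $\la^\e$, and shows that the $L^1$ and $L^2$ norms of the eigenfunctions are comparable. The main step is a power saving bound for the concentration of Hecke eigenfunctions on unions of geodesic tubes.
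\end{abstract}

\maketitle

\section{Introduction and main results}

Let $M$ be a compact surface and suppose that $-\Delta e_\la=\la^2e_\la$. Three closely related quantities record how strongly $e_\la$ concentrates near geodesics: its $L^4$-norm, its $L^1$-norm, and its $L^2$-norm over the tube $\TT_\gamma(\rho)$ of radius $\rho$ about a unit length geodesic $\gamma$. Sogge \cite{S88} and Sogge and Zelditch \cite{SZ} proved that
\begin{equation}\label{1.1}
\|e_\la\|_4\lesssim\la^{1/8}\|e_\la\|_2
\quad\text{and}\quad
\|e_\la\|_2\lesssim\la^{1/4}\|e_\la\|_1,
\end{equation}
and both bounds are attained on the round sphere.

In negative curvature, Huang and Sogge \cite{HS1,HS2} improved \eqref{1.1} for all log-quasimodes $\Phi_\la$, that is, for functions with frequencies in $[\la,\la+(\log\la)^{-1}]$. If $\|\Phi_\la\|_2=1$, their estimates read
\begin{equation}\label{1.2}
\begin{gathered}
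\|\Phi_\la\|_4\lesssim\la^{1/8}(\log\la)^{-1/2},\qquad
\|\Phi_\la\|_1\gtrsim_N\la^{-1/4}(\log\la)^{N}\ \ \forall N,\\
\|\Phi_\la\|_{L^2(\TT_\gamma(\la^{-1/2}))}\lesssim(\log\la)^{-1/2}.
\end{gathered}
\end{equation}
The first of these is sharp for log-quasimodes. In \cite{HS2} they ask for sharp two-sided bounds for the other two quantities on compact hyperbolic manifolds.

For eigenfunctions one expects that no power of $\la$ is needed. The conjecture of Iwaniec and Sarnak \cite{IS,Sa} says that $\|e_\la\|_q\lesssim_\e\la^\e\|e_\la\|_2$ for all $q>2$ on a compact hyperbolic surface. The random wave conjecture \cite{Be,HR} says, more precisely, that the moments of a real normalized eigenfunction tend to those of a standard Gaussian. We shall prove this for the fourth moment of Hecke eigenfunctions on the compact arithmetic surfaces considered in \cite{IS}.

To describe them, fix an indefinite quaternion division algebra over $\Q$, of discriminant $D$, and a maximal order $\OO$ in it. We regard $\OO$ as a lattice in $M_2(\R)$, so that the reduced norm is the determinant. Put
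$$
\OO(n)=\{\gamma\in\OO:\det\gamma=n\},\qquad
\Gamma=\OO(1)/\pm1\subset G=PSL_2(\R),
$$
and let $M=\Gamma\backslash{\mathbb H}^2$ and $X=\Gamma\backslash G$. Both spaces are compact, and we give them their invariant {\em probability} measures. In general $M$ may have cone points. It has none if, for instance, $D$ has a prime factor congruent to $1$ modulo $12$.

For $(n,D)=1$ the Hecke operators
$$
T_nF(x)=n^{-1/2}\sum_{\gamma\in\OO(1)\backslash\OO(n)}F(n^{-1/2}\gamma x)
$$
are self-adjoint on $L^2(X)$, commute with right translations, and satisfy
\begin{equation}\label{hecke}
T_mT_n=\sum_{d|(m,n)}T_{mn/d^2}.
\end{equation}
A {\em Hecke eigenfunction} is a joint eigenfunction of these operators in $L^2(X)$. A {\em Hecke--Maass eigenfunction} is one that is also an eigenfunction of the Laplacian on $M$. The space $L^2(M)$ has an orthonormal basis of real Hecke--Maass eigenfunctions.

\begin{theorem}\label{thm}
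There is a constant $C=C(M)$ such that every real Hecke--Maass eigenfunction with $\|e_\la\|_2=1$ satisfies
\begin{equation}\label{bound}
\|e_\la\|_{L^4(M)}\le C.
\end{equation}
Moreover, for every $\psi\in C(M)$ and every sequence of such eigenfunctions with $\la\to\infty$,
\begin{equation}\label{moment}
\int_M\psi\,e_\la^4\longrightarrow3\int_M\psi .
\end{equation}
\end{theorem}

All the earlier $L^4$-bounds on these surfaces that we know of lose a power of $\la$; see \cite{Ma,HH,HK2}. On the noncompact modular surface, Ki \cite{Ki} proved $\|e_\la\|_4\lesssim_\e\la^\e$, and Buttcane and Khan \cite{BK} obtained the limit $3$ assuming the generalized Lindel\"of hypothesis. We return to these results in \S5.

Theorem \ref{thm} determines the order of the $L^1$-norm of a Hecke--Maass eigenfunction, and it controls concentration on sets of any shape.

\begin{corollary}\label{cor}
For $e_\la$ as in Theorem \ref{thm} we have $\|e_\la\|_1\approx1$, and in fact
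\begin{equation}\label{L1}
\liminf_{\la\to\infty}\|e_\la\|_{L^1(M)}\ge3^{-1/2}.
\end{equation}
For every measurable set $S\subset M$,
\begin{equation}\label{sets}
\|e_\la\|_{L^2(S)}\le C|S|^{1/4}
\quad\text{and}\quad
\lim_{\la\to\infty}\int_Se_\la^2=|S|.
\end{equation}
In particular $\|e_\la\|_{L^2(\TT_\gamma(\rho))}\lesssim\rho^{1/4}$, uniformly in $\gamma$, $\rho$ and $\la$. If $M$ is smooth, then also $\|e_\la\|_{L^2(\gamma)}\lesssim(1+\la)^{1/8}$.
\end{corollary}

The deduction is short, so we give it at once. H\"older's inequality gives $1=\|e_\la\|_2^3\le\|e_\la\|_1\|e_\la\|_4^2$, which yields the statements about $L^1$. It also gives the first part of \eqref{sets}. By \eqref{bound} the functions $e_\la^2$ are bounded in $L^2$, and by Lindenstrauss's theorem \cite{Li} they tend to $1$ as measures. Hence they tend to $1$ weakly in $L^2$, which is the second part of \eqref{sets}. The last assertion is the case $q=4$ of Bourgain's inequality \cite{Bo}, $\|e_\la\|_{L^2(\gamma)}\lesssim(1+\la)^{1/(2q)}\|e_\la\|_q$.

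We shall derive Theorem \ref{thm} from a statement about tubes in the phase space $X$. For $0<\theta\le1/2$ let
\begin{equation}\label{box}
B_\theta=\{h\in G:\ |h_{11}|,|h_{22}|\le3,\ \ |h_{12}|,|h_{21}|\le\theta\}.
\end{equation}
A {\em $\theta$-tube} is a set $xB_\theta\subset X$. It is essentially the $\theta$-neighborhood of a bounded piece of an orbit of the geodesic flow, and its measure is $\approx\theta^2$.

\begin{theorem}\label{tubethm}
There is a constant $c\in(0,1)$ such that, for all $0<\theta\le1/2$ and all Hecke eigenfunctions $F,F'\in L^2(X)$,
\begin{equation}\label{tube}
\int_{B_\theta}\int_X|F(x)|^2|F'(xh)|^2\,dx\,dh
\lesssim\theta^{1+c}\,\|F\|_2^2\|F'\|_2^2 .
\end{equation}
\end{theorem}

Here and below, unless we say otherwise, implicit constants depend only on $M$ and on fixed cutoff and test functions. No differential equation is imposed on $F$ or $F'$, so no frequency appears in \eqref{tube}. This is why \eqref{bound} has no factor $\la^\e$. The exponent $1$ in \eqref{tube} is the critical one: waves meeting at angle $\approx\theta$ contribute $\theta^{-1}$ times an expression of this kind to the fourth moment.

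In \S2 we show that Theorem \ref{tubethm} implies Theorem \ref{thm}. We prove Theorem \ref{tubethm} by bounding the mass of a union of $K$ tubes. An elementary count in \S3 does this when $K$ is well below $1/\theta$, and in \S4 we use a large sieve inequality when $K$ is close to $1/\theta$. The last section compares our arguments with earlier ones and states some problems.

\section{From tubes to the fourth moment}

In this section we assume Theorem \ref{tubethm}. We regard
$$
H=\tfrac12\begin{pmatrix}1&0\\0&-1\end{pmatrix},\quad
H'=\tfrac12\begin{pmatrix}0&1\\1&0\end{pmatrix},\quad
W=\tfrac12\begin{pmatrix}0&-1\\1&0\end{pmatrix}
$$
as real, divergence free vector fields on $X$, and we put
$$
a_t=e^{tH},\qquad k_\alpha=e^{\alpha W},\qquad
H_\alpha=(\cos\alpha)H+(\sin\alpha)H'.
$$
The Casimir operator $\Omega=H^2+H'^2-W^2$ agrees with $\Delta$ on functions on $M$.

Write $u=e_\la$, $\la^2=\frac14+r^2$ and $s=\frac12+ir$. We may assume that $r$ is large. The right translates of $u$ generate a principal series representation. Its circle model is an isometry $\beta\mapsto u[\beta]$ from $L^2(\T,d\vartheta/2\pi)$ into $L^2(X)$, where $\T=\R/2\pi\Z$. This map is continuous from $C^\infty(\T)$ to $C^\infty(X)$, and
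\begin{equation}\label{model}
\begin{gathered}
u[1]=u,\qquad u[\beta](xk_\alpha)=u[\beta(\,\cdot-\alpha)](x),\\
H_\alpha u[\beta]=u\bigl[s\cos(\vartheta-\alpha)\beta+\sin(\vartheta-\alpha)\partial_\vartheta\beta\bigr].
\end{gathered}
\end{equation}
Every $u[\beta]$ is a Hecke eigenfunction. One can think of it as the part of $u$ that travels in the directions selected by $\beta$.

\begin{proposition}\label{arc}
Let $r^{-1/2}\le\e\le10^{-2}$. Suppose that $\beta\in C^\infty(\T)$ is supported in an arc of length $10\e$ and that $|\partial^k\beta|\le\e^{-k}$ for $0\le k\le5$. Then
\begin{equation}\label{arcest}
\|u[\beta]\|_{L^4(X)}^4\lesssim\e^{1+c}.
\end{equation}
\end{proposition}

We first deduce Theorem \ref{thm} from the proposition. A fixed partition of unity gives
\begin{equation}\label{C5}
\|u[\beta]\|_4\lesssim\|\beta\|_{C^5},\qquad\beta\in C^\infty(\T),
\end{equation}
and $\beta=1$ is \eqref{bound}. For \eqref{moment} we need three limits.

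\begin{lemma}\label{limits}
Fix real functions $\beta,\tilde\beta,\beta_1,\dots,\beta_4\in C^\infty(\T)$, and fix $\psi\in C^\infty(X)$. As $r\to\infty$:

{\rm(i)} $\overline{u[\beta]}-u[\beta(\,\cdot+\pi)]\to0$ in $L^4(X)$.

{\rm(ii)} $u[\beta]\overline{u[\tilde\beta]}\to\int\beta\tilde\beta\,d\vartheta/2\pi$ weakly in $L^2(X)$.

{\rm(iii)} $\int\psi\prod_{j=1}^4u[\beta_j]\to0$, provided that $\sum_je^{i\vartheta_j}\ne0$ whenever $\vartheta_j\in\operatorname{supp}\beta_j$ for all $j$.
\end{lemma}

\begin{proof}
Let $u_n=u[e^{in\vartheta}]$. By \eqref{C5}, $\|u_n\|_4\lesssim(1+|n|)^5$, so we may expand everything in Fourier series, uniformly in $r$. By \eqref{model},
$$
(H\pm iH')u_n=(s\pm n)u_{n\pm1}.
$$
Since $u_0$ is real, it follows that
$$
\overline{u_n}=\Bigl(\prod_{0\le j<|n|}\frac{s+j}{\bar s+j}\Bigr)u_{-n}
=\bigl((-1)^n+O(n^2/r)\bigr)u_{-n},
$$
which gives (i).

Lindenstrauss's theorem \cite{Li} says that the microlocal lifts $\sum_nu_0\overline{u_n}$ of Zelditch \cite{Ze} converge to the invariant probability measure on $X$. In other words, $u_0\overline{u_n}\to\delta_{0n}$ in the sense of distributions for each $n$. Dividing the identity
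$$
(H+iH')(u_m\overline{u_{n+1}})
=(s+m)u_{m+1}\overline{u_{n+1}}+(\bar s-n-1)u_m\overline{u_n}
$$
by $ir$ shows that $u_{m+1}\overline{u_{n+1}}-u_m\overline{u_n}\to0$ in the same sense. Thus $u_m\overline{u_n}\to\delta_{mn}$. The products are bounded in $L^2$, so (ii) follows.

For $\Theta\in C^\infty(\T^4)$ let
$I(\Theta)=\sum_{n\in\Z^4}\widehat\Theta(n)\int\psi\,u_{n_1}u_{n_2}u_{n_3}u_{n_4}$.
For fixed $\Theta$ this is $O(1)$. Since $\int H_\alpha f=0$ for smooth $f$, \eqref{model} gives
$$
I\Bigl(\sum_j\cos(\vartheta_j-\alpha)\,\Theta\Bigr)=O(1/r).
$$
Taking $\alpha=0$ and $\alpha=\pi/2$, we get $I(\sum_je^{i\vartheta_j}\Theta)\to0$. The choice $\Theta=\prod_j\beta_j(\vartheta_j)/\sum_je^{i\vartheta_j}$ gives (iii).
\end{proof}

\begin{proof}[Proof of \eqref{moment}]
By \eqref{bound} we may assume that $\psi$ is smooth on $X$. Fix a real $\chi\in C_0^\infty((-1,1))$ with $\sum_{j\in\Z}\chi(\,\cdot-j)=1$. Let $Q$ be a large even integer and $\e=2\pi/Q$. We shall let $r\to\infty$ first and $\e\to0$ afterwards. For $a\in\Z/Q\Z$, let $\beta_a$ be the periodization of $\chi(\vartheta/\e-a)$, and put
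$$
\tilde\beta_a=\sum_{|a'-a|\le2}\beta_{a'},\quad
v_a=u[\beta_a],\quad\tilde v_a=u[\tilde\beta_a],\quad
f_a=v_a\overline{\tilde v_a}.
$$
By \eqref{arcest} and Lemma \ref{limits}(ii),
\begin{equation}\label{fa}
\|v_a\|_4^4\lesssim\e^{1+c},\qquad
\|f_a\|_2\lesssim\e^{(1+c)/2},\qquad
f_a\to1/Q\ \text{ weakly in }L^2 .
\end{equation}

Expand $u^4=(\sum_av_a)^4$. Four unit vectors in the plane with sum zero form two antipodal pairs. So by Lemma \ref{limits}(iii), a quadruple of indices contributes $o(1)$ unless it splits into two pairs $a,a'$, each with $|a-a'-Q/2|\le2$ modulo $Q$. There are three ways of pairing four indices. Only $O(Q)$ quadruples admit more than one such pairing, and by \eqref{fa} each of them contributes $O(\e^{1+c})$. Using Lemma \ref{limits}(i), we conclude that
\begin{equation}\label{wick}
\int\psi u^4=3\sum_{a,b}\int\psi f_af_b+O(\e^c)+o(1).
\end{equation}

To pass to the limit in the products $f_af_b$, we use the currents $J_a=(J_a^1,J_a^2)$ given by
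$$
J_a^1=\frac{(Hv_a)\overline{\tilde v_a}-v_aH\overline{\tilde v_a}}{2ir},\qquad
J_a^2=\frac{(H'v_a)\overline{\tilde v_a}-v_aH'\overline{\tilde v_a}}{2ir}.
$$
The functions $v_a$ and $\overline{\tilde v_a}$ have the same Casimir eigenvalue, so
$$
HJ_a^1+H'J_a^2=(2ir)^{-1}\bigl((W^2v_a)\overline{\tilde v_a}-v_aW^2\overline{\tilde v_a}\bigr).
$$
By \eqref{model} and \eqref{C5}, for fixed $\e$ this function is bounded in $L^2$, and so are $J_a$ and $WJ_a$. Hence the vector field $J_b^1H+J_b^2H'$ and its divergence are bounded in $L^2$. The one-form taking the values $-J_a^2,\,J_a^1,\,0$ on $H,\,H',\,W$ is bounded in $L^2$ together with its exterior derivative.

Under these conditions the div--curl lemma of Murat and Tartar \cite{Mu} says that the pairing of the form with the field converges, as a distribution, to the pairing of their weak limits. Thus, along any subsequence on which the $J_a$ have weak limits $J_a^\infty$,
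\begin{equation}\label{divcurl}
\int\psi\det(J_a,J_b)\to\int\psi\det(J_a^\infty,J_b^\infty).
\end{equation}

Proposition \ref{arc} applies to fixed multiples of $\e^{-1}(\cos\vartheta-\cos a\e)\beta_a$, and to the similar functions formed with $\sin\vartheta$ or $\tilde\beta_a$. By \eqref{model}, for $r$ large in terms of $\e$ we therefore have
$$
J_a=(\cos a\e,\sin a\e)f_a+O_{L^2}\bigl(\e\cdot\e^{(1+c)/2}\bigr).
$$
The same holds for $J_a^\infty$, with $1/Q$ in place of $f_a$. Inserting this in \eqref{divcurl}, and also using \eqref{fa} directly, we obtain
$$
\limsup_{r\to\infty}\Bigl|\int\psi\,(f_af_b-Q^{-2})\Bigr|
\lesssim\e^{1+c}\min\Bigl(1,\frac{\e}{|\sin(a-b)\e|}\Bigr).
$$
The sum of the right side over $a$ and $b$ is $O(\e^c\log(1/\e))$. By \eqref{wick}, $\limsup|\int\psi(u^4-3)|\lesssim\e^c\log(1/\e)$, and letting $\e\to0$ proves \eqref{moment}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{arc}]
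We carry out the biorthogonality argument of Fefferman and C\'ordoba \cite{Fe,Co} on $X$. By \eqref{model} we may center the arc at $0$. Put $N=r^{1/2}$ and $\alpha_j=j/N$, and write
$$
u[\beta]=\sum_{|\alpha_j|\le6\e}w_j,\qquad w_j=u[\beta\,\chi(N\vartheta-j)].
$$
Consider the operators $R_j=H_{\alpha_j}-ir$ and $R_j'=N^{-1}H_{\alpha_j+\pi/2}$. In the circle model, and in the variable $y=N\vartheta-j$, they are
\begin{equation}\label{R}
\begin{aligned}
R_j&=iN^2\bigl(\cos\tfrac yN-1\bigr)+\tfrac12\cos\tfrac yN+N\sin\tfrac yN\,\partial_y,\\
R_j'&=sN^{-1}\sin\tfrac yN-\cos\tfrac yN\,\partial_y .
\end{aligned}
\end{equation}
For bounded $y$, the coefficients and all their derivatives are bounded uniformly in $N$. Let $U_j$ be the sum of the functions $|{\mathcal R}w_j|$ over all words ${\mathcal R}$ of length at most $3$ in $R_j$ and $R_j'$.

We claim that, for $i\le j$ and $k\le l$,
\begin{equation}\label{biorth}
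\Bigl|\int w_iw_j\overline{w_kw_l}\Bigr|
\lesssim(1+|i-k|+|j-l|)^{-3}\int U_iU_jU_kU_l .
\end{equation}
For any $\alpha$ we have
$$
H_\alpha=ir\cos(\alpha-\alpha_j)+\cos(\alpha-\alpha_j)R_j+N\sin(\alpha-\alpha_j)R_j'.
$$
Write $\alpha_i=\sigma-d$, $\alpha_j=\sigma+d$, $\alpha_k=\sigma'-d'$ and $\alpha_l=\sigma'+d'$, with $d,d'\ge0$. Using $\int H_\alpha f=0$ three times, we bound the left side of \eqref{biorth} by $CL(\alpha)^{-3}\int U_iU_jU_kU_l$, where
$$
L(\alpha)=\frac{N^2\,|\cos d\cos(\alpha-\sigma)-\cos d'\cos(\alpha-\sigma')|}
{1+N\max_{m\in\{i,j,k,l\}}|\sin(\alpha-\alpha_m)|}.
$$
We always have $L(\sigma+\pi/2)\gtrsim N|\sigma-\sigma'|$. If $|\sigma-\sigma'|<|d-d'|/10$, take $\alpha=\sigma$ instead. The numerator is then $\gtrsim N^2|d-d'|(d+d')$. The denominator is $\lesssim N(d+d')$, because $N(d+d')\ge1/2$. So $L(\sigma)\gtrsim N|d-d'|$ in this case. Together with the trivial bound, this proves \eqref{biorth}. Schur's test now gives
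\begin{equation}\label{square}
\|u[\beta]\|_4^4\lesssim\int_X\Bigl(\sum_jU_j^2\Bigr)^2 .
\end{equation}

Next we dominate all the $U_j$ by translates of one function. For $b\in C_0^\infty((-3,3))$ let $F_b=N^{1/2}u[b(N\,\cdot\,)]$. Fix $\chi_0\in C_0^\infty((-3,3))$ equal to $1$ on $[-2,2]$, and put $b_m(y)=\chi_0(y)e^{imy}$ and
$$
\Psi(x)=\sum_{m\in\Z}\frac1{1+m^2}\int_{-1}^1|F_{b_m}(xa_t)|^2\,dt .
$$
Each $F_{b_m}(\,\cdot\,a_t)$ is a Hecke eigenfunction of norm $O(1)$. Theorem \ref{tubethm} therefore gives
\begin{equation}\label{Psi}
\int_{B_\theta}\int_X\Psi(x)\Psi(xh)\,dx\,dh\lesssim\theta^{1+c}.
\end{equation}

Let $b$ be supported in $[-2,2]$. Expanding it in a Fourier series on $[-\pi,\pi]$ and using the Cauchy--Schwarz inequality, we get the pointwise bound
$$
|F_b|^2\lesssim\|b\|_{C^1}^2\sum_m(1+m^2)^{-1}|F_{b_m}|^2 .
$$
By \eqref{R}, the same bound holds for $(H-ir)F_b$, with $\|b\|_{C^2}$ in place of $\|b\|_{C^1}$. Sobolev's inequality for $t\mapsto e^{-irt}F_b(xa_t)$ then gives $|F_b(xa_t)|^2\lesssim\|b\|_{C^2}^2\Psi(x)$ for $|t|\le1$.

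If $|\alpha-\alpha_j|\le1/N$, then by \eqref{R} each term of $U_j(x)$ has the form $N^{-1/2}|F_b(xk_\alpha)|$, with $b$ supported in $[-2,2]$ and $\|b\|_{C^2}\lesssim1$. Averaging over these $\alpha$ and summing over $j$, we obtain
$$
\sum_jU_j(x)^2\lesssim\int_{|\alpha|\le7\e}\Psi(xk_\alpha a_t)\,d\alpha
\quad\text{for every }|t|\le1 .
$$
We use this for both factors in \eqref{square} and average over the two values of $t$. This gives
$$
\|u[\beta]\|_4^4\lesssim\e\int_{|\alpha|\le14\e}\int_0^1\!\!\int_0^1\!\!\int_X
\Psi(x)\Psi(xa_tk_\alpha a_{t'})\,dx\,dt\,dt'\,d\alpha .
$$
In this range $a_tk_\alpha a_{t'}\in B_{|\alpha|}$. For $\alpha\ne0$ the variables $(t,\alpha,t')$ are coordinates on $G$, in which Haar measure is a constant times $|\sin\alpha|\,dt\,d\alpha\,dt'$. By \eqref{Psi}, the region $\theta/2\le|\alpha|\le\theta$ contributes $O(\e\,\theta^{-1}\theta^{1+c})$. Summing over dyadic $\theta\lesssim\e$ proves \eqref{arcest}.
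\end{proof}

\section{Concentration on few tubes}

We now turn to Theorem \ref{tubethm}, in which we may assume that $\theta$ is small. Fix a Hecke eigenfunction $F$ with $\|F\|_2=1$, and let $d\mu=|F|^2dx$. The theorem rests on the following two bounds.

\begin{proposition}\label{few}
If $Z$ is a union of $K$ $\theta$-tubes and $P\ge\theta^{-1/2}$, then
\begin{equation}\label{fewest}
\mu(Z)\lesssim(\log P)^4\bigl(P^{-1}+KP^2\theta^2\bigr).
\end{equation}
\end{proposition}

\begin{proposition}\label{many}
There is a constant $c_1\in(0,1/4)$ such that $\mu(Z)\lesssim\theta^{c_1}$ whenever $Z$ is a union of at most $\theta^{-9/8}$ $\theta$-tubes.
\end{proposition}

Let us check that these imply \eqref{tube}. The set $B_\theta$ is symmetric, and its $k$-fold product $B_\theta^k$ has measure $O_k(\theta^2)$. Define $B'$ as in \eqref{box}, with $3/2$ and $\theta/3$ in place of $3$ and $\theta$. Then $B'B'\subset B_\theta$ and $|B'|\approx\theta^2$.

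Take a maximal family of disjoint sets $x_iB'$ in $X$. The tubes $\TT_i=x_iB_\theta$ cover $X$, and comparing volumes shows that each $x_iB_\theta^2$ meets $O(1)$ of the sets $x_jB_\theta^2$. By the Cauchy--Schwarz inequality, the left side of \eqref{tube} is at most a constant times
$$
\Bigl(\sum_i\|F\|_{L^2(\TT_i)}^4\Bigr)^{1/2}\Bigl(\sum_i\|F'\|_{L^2(\TT_i)}^4\Bigr)^{1/2}.
$$
It therefore suffices to show that $\sum_i\mu(\TT_i)^2\lesssim\theta^{1+c}$.

Arrange the numbers $\mu(\TT_i)$ in decreasing order $m_1\ge m_2\ge\cdots$. Then $Km_K\lesssim\mu(Z)$, where $Z$ is the union of the first $K$ tubes. Let $c=c_1/4$ and $K_1=\theta^{-1+6c}$. Taking $P=\theta^{-1/2-c}$ in \eqref{fewest} gives
$$
\sum_{K\le K_1}m_K^2\lesssim|\log\theta|^8\bigl(\theta^{1+2c}+K_1\theta^{2-4c}\bigr)\lesssim\theta^{1+c}.
$$
For $K_1<K\le\theta^{-9/8}$, Proposition \ref{many} gives $m_K\lesssim\theta^{4c}/K$. For larger $K$ we use $m_K\lesssim1/K$. Hence
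$$
\sum_{K>K_1}m_K^2\lesssim\theta^{8c}/K_1+\theta^{9/8}\lesssim\theta^{1+c},
$$
and Theorem \ref{tubethm} follows.

Both propositions begin with the amplifier of Iwaniec and Sarnak \cite{IS}. Let $T_nF=\tau(n)F$. By \eqref{hecke}, $\tau(p)^2-\tau(p^2)=1$. So for every large $P$ there are $\iota\in\{1,2\}$ and a set $\PP$ of primes in $[P,2P]$ such that
$$
\#\PP\gtrsim P/\log P\quad\text{and}\quad|\tau(p^\iota)|\ge1/2\ \text{ for }p\in\PP .
$$
Put $\A=\sum_{p\in\PP}T_{p^\iota}$. This operator preserves positivity, and $\A|F|\ge\frac12(\#\PP)|F|$ pointwise. We iterate this inequality and pair it with $f=\one_Z|F|$, for which $\|f\|_2^2=\mu(Z)$. The result is $(\frac12\#\PP)^j\mu(Z)\le\|\A^jf\|_2$. If $\mu(Z)>0$, this means that
\begin{equation}\label{amp}
\mu(Z)\lesssim\Bigl(\frac{\log P}P\Bigr)^{2j}\frac{\|\A^jf\|_2^2}{\|f\|_2^2}
\le\Bigl(\frac{\log P}P\Bigr)^{2j}\|\A^{2j}\one_Z\|_\infty,\qquad j=1,2.
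\end{equation}
The second inequality is Schur's test for the operator $\one_Z\A^{2j}\one_Z$.

To estimate the right side we need to count Hecke translates in a tube.

\begin{lemma}\label{count}
Let $x$ and $g$ lie in a fixed compact subset of $SL_2(\R)$, and let $N\ge1$.

{\rm(i)} There are $O(N+N^2\theta^2)$ elements $\gamma\in\OO$ with $0<\det\gamma\le N$ and $(\det\gamma)^{-1/2}\gamma x\in gB_\theta$.

{\rm(ii)} There are $O(N+N^3\theta^2)$ distinct matrices $y\in\bigcup_{m\le N}m^{-1}\OO(m^2)$ with $yx\in gB_\theta$.
\end{lemma}

\begin{proof}
In (i) the matrices $g^{-1}\gamma x$ are separated by a fixed constant. They lie in a box with two sides $O(\sqrt N)$ and two sides $O(\theta\sqrt N)$. So there are $O(N(1+\theta\sqrt N)^2)$ of them.

In (ii), let $y=\gamma/m$ and $y'=\gamma'/m'$ be distinct. If the bar denotes quaternionic conjugation, then
$$
\det(y-y')=2-\frac{\operatorname{tr}(\gamma\overline{\gamma'})}{mm'}\in\frac1{mm'}\Z .
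$$
This number is not zero, because $y-y'$ is a nonzero element of a division algebra. Hence $|\det(g^{-1}(y-y')x)|\ge N^{-2}$, and so the matrices $g^{-1}yx$ are separated by a constant times $1/N$. In the coordinates $(h_{11},h_{12},h_{21})$, the set $B_\theta$ has sides $O(1)$, $O(\theta)$ and $O(\theta)$. It thus contains $O(N(1+N\theta)^2)$ of these matrices.
\end{proof}

\begin{proof}[Proof of Proposition \ref{few}]
Note that $P^4\theta^2\ge1$. We treat the two values of $\iota$ separately.

(i) $\iota=1$. By \eqref{hecke}, $\A^4=\sum_nc_nT_n$ with $c_n\ge0$, where $n$ runs over products of zero, two or four primes of $\PP$. In these three cases $c_n$ is $O(P^2)$, $O(P)$ and $O(1)$, respectively. For a single tube $\TT$, Lemma \ref{count}(i) gives
$$
\A^4\one_\TT\lesssim P^2+P\cdot P^{-1}(P^2+P^4\theta^2)+P^{-2}(P^4+P^8\theta^2)\lesssim P^6\theta^2 .
$$
By \eqref{amp} with $j=2$, we get $\mu(Z)\lesssim(\log P)^4KP^2\theta^2$.

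(ii) $\iota=2$. By \eqref{hecke},
$$
\A^2=\sum_{p,q\in\PP}T_{p^2q^2}+\sum_{p\in\PP}(T_{p^2}+1).
$$
For $y$ as in Lemma \ref{count}(ii), let $d(y)$ be the least positive integer $d$ with $dy\in\OO$. Then $T_{m^2}f(x)$ is $m^{-1}$ times the sum of $f(yx)$ over the cosets $\OO(1)y$ with $d(y)\mid m$. Consequently $\A^2f(x)=\sum_yc_{d(y)}f(yx)$, where
$$
c_1\lesssim P,\qquad c_p\lesssim P^{-1},\qquad c_{pq}\lesssim P^{-2}\qquad(p,q\in\PP),
$$
and all other $c_d$ vanish. Only the trivial coset has $d(y)=1$. By Lemma \ref{count}(ii),
$$
\A^2\one_Z\lesssim P+KP^{-1}(P+P^3\theta^2)+KP^{-2}(P^2+P^6\theta^2)\lesssim P+KP^4\theta^2 .
$$
Now \eqref{amp} with $j=1$ gives \eqref{fewest}.
\end{proof}

\section{Concentration on many tubes}

It remains to prove Proposition \ref{many}. The bound \eqref{fewest} is trivial once $K\ge1/\theta$, so we now estimate $\|\A f\|_2$ spectrally. We shall show that $\A$ is large on very few representations, and that a function adapted to $Z$ has only a small component in any one of them.

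Decompose $L^2(X)={\mathbb C}\oplus\bigoplus\pi$, where each $\pi$ is an infinite dimensional irreducible representation of $G$ on which the $T_n$ act by scalars $\tau_\pi(n)$. Let $X_\pm=H'\mp W$ generate the two horocycle flows. Then
\begin{equation}\label{lie}
[H,X_\pm]=\pm X_\pm,\qquad[X_+,X_-]=2H,\qquad\Omega=H^2-H+X_+X_- .
\end{equation}
The operator $\Omega$ acts on $\pi$ by a real number $\kappa_\pi$, and we put $\nu_\pi=1+|\kappa_\pi|^{1/2}$. We call a smooth function $v$ {\em $\theta$-adapted} if
$$
\|Y_1\cdots Y_kv\|_2\le C_k\quad\text{for all }k\ge0\text{ and }Y_1,\dots,Y_k\in\{H,\theta X_+,\theta X_-\},
$$
where the $C_k$ are fixed constants.

\begin{lemma}\label{one}
If $v\in\pi$ is $\theta$-adapted, then $\|v\|_4\lesssim\nu_\pi^{3/16}|\log\theta|$, uniformly in $\pi$.
\end{lemma}

\begin{lemma}\label{sieve}
There is an integer $\ell\ge2$ with the following property. Let $P=\theta^{-1/4}$, let $\PP$ be any set of primes in $[P,2P]$, and let $\iota\in\{1,2\}$. Then, for every $\e>0$, the numbers $b_\pi=\sum_{p\in\PP}\tau_\pi(p^\iota)$ satisfy
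$$
\sum_{\nu_\pi\le\theta^{-2}}|b_\pi|^{2\ell}\lesssim_\e P^{2\ell+\e}.
$$
\end{lemma}

We postpone the proofs of the lemmas and first finish the main argument.

\begin{proof}[Proof of Proposition \ref{many}]
Take $P=\theta^{-1/4}$, and choose $\PP$, $\iota$ and $\A$ as in \S3. Let $f\ge0$ be supported in $Z$, with $\|f\|_2=1$. By \eqref{amp} it suffices to show that
\begin{equation}\label{goal}
\|\A f\|_2^2\lesssim P^2\theta^{1/(66\ell)},
\end{equation}
for then we can take $c_1=1/(70\ell)$.

We first replace $f$ by an adapted function. Let $\phi_0(x)^2$ and $\phi_1(x)^2$ be the averages of $f(xh)^2$ over $h\in B_\theta$ and over $h\in B_\theta^2$, respectively. Since $\A$ is a positive combination of left translations, Minkowski's inequality in $h$ gives $\|\A f\|_2\le\|\A\phi_0\|_2$. Also $\phi_0(x)\lesssim\phi_1(xh)$ for all $h\in B_\theta$.

Let $k$ be a probability density supported in $B_\theta$ which, up to normalization, is a fixed smooth bump function of $(h_{11},h_{12}/\theta,h_{21}/\theta)$ near $(1,0,0)$. Put $\phi(x)=\int\phi_1(xh)k(h)\,dh$. Then $\phi_0\lesssim\phi$, and so
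\begin{equation}\label{phi}
\|\A f\|_2\lesssim\|\A\phi\|_2,\qquad\|\phi\|_2\le1,\qquad
|\operatorname{supp}\phi|\le|ZB_\theta^3|\lesssim\theta^{7/8}.
\end{equation}
In the coordinates just used, the right invariant vector fields associated with $H$ and $\theta X_\pm$ have coefficients that are bounded in $C^\infty$, uniformly in $\theta$. Hence $\phi$ is $\theta$-adapted. So are its components $\phi_\pi$, because the projection onto $\pi$ commutes with $G$.

The projection of $\phi$ onto the constants has squared norm $O(\theta^{7/8})$, by \eqref{phi}. By \eqref{lie}, $\|\Omega^3\phi\|_2\lesssim\theta^{-6}$, so the components with $\nu_\pi>\theta^{-13/12}$ have total squared norm $O(\theta)$. Since $\|\A\|\lesssim P^2$, these two parts contribute $O(P^4\theta^{7/8})=O(P^2\theta^{3/8})$ to $\|\A\phi\|_2^2$.

If $\nu_\pi\le\theta^{-13/12}$, then H\"older's inequality, \eqref{phi} and Lemma \ref{one} give
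$$
\|\phi_\pi\|_2^2=\langle\phi,\phi_\pi\rangle
\le|\operatorname{supp}\phi|^{1/4}\|\phi_\pi\|_4
\lesssim\theta^{\frac7{32}-\frac{13}{64}}|\log\theta|\lesssim\theta^{1/65}.
$$
We sum over these $\pi$, using H\"older's inequality, the bound $\sum\|\phi_\pi\|_2^2\le1$, and Lemma \ref{sieve}:
$$
\sum|b_\pi|^2\|\phi_\pi\|_2^2
\le\Bigl(\sum|b_\pi|^{2\ell}\Bigr)^{1/\ell}\max\|\phi_\pi\|_2^{2/\ell}
\lesssim_\e P^{2+\e}\theta^{1/(65\ell)} .
$$
This proves \eqref{goal}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{sieve}]
We use the unconditional large sieve of Thorner and Zaman \cite{TZ}, which extends that of Duke and Kowalski \cite{DK}. The following weak form is enough. For each $d$ there is an $A$ such that, for all $N,Q\ge1$ and all complex numbers $c_n$,
\begin{equation}\label{ls}
\sum_\Pi\Bigl|\sum_{n\le N,\ (n,q_\Pi)=1}c_n\la_\Pi(n)\Bigr|^2
\lesssim_{d,\e}(NQ)^\e(N+Q^A)\sum_{n\le N}|c_n|^2 .
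\end{equation}
Here $\Pi$ runs over the cuspidal automorphic representations of $GL_d$ over $\Q$ with trivial central character and analytic conductor at most $Q$. The integer $q_\Pi$ is the conductor, and the $\la_\Pi(n)$ are the Dirichlet coefficients of $L(s,\Pi)$.

The Jacquet--Langlands correspondence \cite{JL} attaches to each $\pi$ a cuspidal representation $\pi'$ of $GL_2$ with the same Hecke eigenvalues and Casimir eigenvalue. It has conductor $D$ and trivial central character. By multiplicity one, each $\pi'$ arises from at most two $\pi$. If $\iota=1$ we take $\Pi=\pi'$.

If $\iota=2$ we take $\Pi=\operatorname{Sym}^2\pi'$. At the primes dividing $D$, $\pi'$ is a twist of the Steinberg representation, so it is not dihedral. Hence $\Pi$ is a cuspidal representation of $GL_3$, by Gelbart and Jacquet \cite{GJ}. By Ramakrishnan \cite{Ra}, it determines $\pi'$ up to a quadratic twist, and the twisting character must be unramified at the primes not dividing $D$.

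In both cases each $\Pi$ arises from $O(1)$ representations $\pi$, its analytic conductor is $O(\nu_\pi^3)$, and $b_\pi=\sum_{p\in\PP}\la_\Pi(p)$.

Each power $\la_\Pi(p)^k$ is a linear combination, with coefficients independent of $p$ and $\Pi$, of the numbers $\la_\Pi(p^i)$ with $0\le i\le k$. This follows from \eqref{hecke}, together with $\tau_\pi(p^{2i})=\la_\Pi(p^i)-\la_\Pi(p^{i-2})$ for $i\ge2$ when $\iota=2$. Hence
$$
b_\pi^\ell=\sum_{n\le(2P)^\ell}c_n\la_\Pi(n),
$$
where $c_n$ does not depend on $\pi$ and is supported on products of $i\le\ell$ primes of $\PP$.

If a tuple $(p_1,\dots,p_\ell)$ contributes to such an $n$, then at least $i$ of its entries divide $n$, and every other prime in it occurs at least twice. So $|c_n|\lesssim_\ell P^{(\ell-i)/2}$, and therefore $\sum|c_n|^2\lesssim_\ell P^\ell$. We apply \eqref{ls} with $N=(2P)^\ell$ and $Q\approx\theta^{-6}=P^{24}$. Any fixed $\ell\ge\max(2,24A)$ then gives the lemma.
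\end{proof}

\begin{proof}[Proof of Lemma \ref{one}]
We begin with a Sobolev inequality of Bernstein and Reznikov \cite{BR}. For every smooth $v\in\pi$ and every $L\ge1$,
\begin{equation}\label{sup}
\|v\|_\infty\lesssim L^{1/2}\Bigl(\|v\|_2+L^{-1}\sum_{Y\in\{H,X_+,X_-\}}\|Yv\|_2\Bigr),
\end{equation}
uniformly in $\pi$. To see this, take an orthonormal basis $\{\varphi_n\}$ of $\pi$ with $W\varphi_n=in\varphi_n$. Each integer $n$ occurs at most once, so the function $S=\sum(1+n^2/L^2)^{-1}|\varphi_n|^2$ has integral $O(L)$. By the Cauchy--Schwarz inequality,
$$
|v(x)|^2\le S(x)\bigl(\|v\|_2^2+L^{-2}\|Wv\|_2^2\bigr).
$$
Apply this to $v(\,\cdot\,g^{-1})$ at the point $xg$, and integrate over $g$ in a fixed compact neighborhood of the identity. This gives \eqref{sup}.

Now write $\nu=\nu_\pi$ and $\kappa=\kappa_\pi$, and let $E=-iX_+$, which is self-adjoint on $\pi$. For $\psi\in C_0^\infty(\R)$, the operator $\psi(E)$ is an average of translations along the horocycle flow, and \eqref{lie} gives
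\begin{equation}\label{comm}
[H,\psi(E)]=E\psi'(E),\qquad[X_-,\psi(E)]=2i\psi'(E)H+iE\psi''(E).
\end{equation}
In particular $H$ and $X_\pm$ do not enlarge the $E$-spectrum of a vector. Translation by $a_t$ preserves all $L^q$-norms, commutes with $H$, and rescales $X_+$ and $X_-$ by reciprocal factors.

Take a smooth dyadic decomposition
$$
v=\psi_0(E/\theta)v+\sum_\pm\sum_{\Lambda=\theta,2\theta,4\theta,\dots}\psi_1(\pm E/\Lambda)v,
\qquad\operatorname{supp}\psi_1\subset[1,4].
$$
By \eqref{comm}, the first term $v_0$ satisfies $\|Hv_0\|_2\lesssim1$, $\|X_+v_0\|_2\lesssim\theta$ and $\|X_-v_0\|_2\lesssim1/\theta$. After a suitable translation by $a_t$ all three norms are $O(1)$, and so $\|v_0\|_\infty\lesssim1$ by \eqref{sup}. The other terms satisfy
$$
\|H^k\psi_1(\pm E/\Lambda)v\|_2\lesssim_k\min\bigl(1,(\theta\Lambda)^{-1}\bigr),
$$
and the right side has sum $O(|\log\theta|)$. Translating each term by a suitable $a_t$, we are reduced to proving
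\begin{equation}\label{w}
\|w\|_4^4\lesssim\nu^{3/4}
\end{equation}
for smooth $w\in\pi$ with $\|H^kw\|_2\lesssim_k1$ and with $E$-spectrum in $[\nu,4\nu]$ or in $[-4\nu,-\nu]$. The two cases are alike, and we treat the first.

On vectors with this spectrum, \eqref{lie} gives
\begin{equation}\label{Xminus}
X_-=-iE^{-1}(\kappa+H-H^2).
\end{equation}
If $\nu\le100$, then \eqref{w} follows from \eqref{sup} and \eqref{Xminus}. Otherwise $|\kappa|\approx\nu^2$. Put $N=\nu^{1/2}$ and, with $\chi$ as in \S2,
$$
w=\sum_{j\approx N}w_j,\qquad w_j=\chi(E/N-j)w,\qquad\xi_j=jN,\qquad\eta_j=-\kappa/\xi_j .
$$
Let ${\mathcal R}_j$ be a fixed word in the three operators
$$
N^{-1}H,\qquad N^{-1}(X_+-i\xi_j),\qquad N^{-1}(X_--i\eta_j).
$$
By \eqref{comm}, \eqref{Xminus} and induction on the length of the word, ${\mathcal R}_jw_j$ is a sum of $O(1)$ terms $b(E/N-j)H^kw$. Here $k=O(1)$, and $b$ lies in a bounded subset of $C_0^\infty((-1,1))$.

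Each such term has squared norm $O(1/N)$. Indeed, choose $\psi\in C_0^\infty(\R)$ with $\|\psi\|_\infty\lesssim N$ and $\psi'(\xi)=|b(\xi/N-j)|^2$ on $[\nu,4\nu]$. For $w'=H^kw$, \eqref{comm} gives
$$
\nu\|b(E/N-j)w'\|_2^2\le\langle[H,\psi(E)]w',w'\rangle
\le2\|\psi\|_\infty\|w'\|_2\|Hw'\|_2\lesssim N .
$$

The $E$-spectra of the vectors ${\mathcal R}_jw_j$ have bounded overlap. So if $\sum|c_j|^2=1$, the vector $\sum c_j{\mathcal R}_jw_j$ has norm $O(N^{-1/2})$, and its first derivatives have norm $O(\nu N^{-1/2})$. By \eqref{sup} with $L=\nu$, it is $O(N^{1/2})$ at every point. Let $U_j$ be the sum of $|{\mathcal R}_jw_j|$ over the words of length at most $3$. Taking the supremum over the $c_j$, we have shown that
\begin{equation}\label{U}
\sup_X\sum_jU_j^2\lesssim N\qquad\text{and}\qquad\int_X\sum_jU_j^2\lesssim1 .
\end{equation}

Finally, let $z_{ij}=N^{-1}(\xi_i+\xi_j,\eta_i+\eta_j)\in\R^2$. Integrating by parts three times with $X_+$ or with $X_-$ gives
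$$
\Bigl|\int w_iw_j\overline{w_kw_l}\Bigr|\lesssim(1+|z_{ij}-z_{kl}|)^{-3}\int U_iU_jU_kU_l .
$$
If $m=i+j$ and $d=i-j$, then
$$
z_{ij}=\Bigl(m,\ -\frac\kappa\nu\cdot\frac{4m}{m^2-d^2}\Bigr).
$$
For fixed $m$, the derivative of the second coordinate with respect to $d^2$ has size $\approx1/N$. A unit square therefore contains $z_{ij}$ for only $O(N^{1/2})$ pairs $(i,j)$. By Schur's test and \eqref{U},
$$
\|w\|_4^4\lesssim N^{1/2}\int_X\Bigl(\sum_jU_j^2\Bigr)^2\lesssim N^{3/2}=\nu^{3/4}.
$$
This is \eqref{w}, and the proofs of Theorems \ref{tubethm} and \ref{thm} are complete.
\end{proof}

\section{Comparison with earlier results and open problems}

Most earlier work on the fourth moment concerns the modular surface and its congruence covers, and passes through triple product $L$-functions. A conditional bound $\|e_\la\|_4\lesssim_\e\la^\e$, due to Sarnak and Watson, was announced in \cite{Sa}. Humphries and Khan \cite{HK2} proved $\|e_\la\|_4\lesssim_\e\la^{3/152+\e}$ by spectral reciprocity, and Ki \cite{Ki} reached $\la^\e$ using the Fourier expansion at the cusp. Unconditional asymptotics were obtained for dihedral forms by Humphries and Khan \cite{HK1}, and for the regularized fourth moment of Eisenstein series by Djankovi\'c and Khan \cite{DjK}. Our proof uses no central values of $L$-functions. Lindenstrauss's theorem enters only in identifying the limit \eqref{moment}, and is not needed for \eqref{bound}.

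The link between $L^4$-norms and geodesic tubes is due to Bourgain \cite{Bo} and Sogge \cite{S11}, and its microlocal form to Blair and Sogge \cite{BS}. Marshall \cite{Ma} and Hou and Huang \cite{HH} combined it with amplification on a single tube. In particular Marshall proved $\|e_\la\|_{L^2(\gamma)}\lesssim_\e\la^{3/14+\e}$, which Corollary \ref{cor} improves.

Hecke operators were used to bound the mass of tubes in $X$ by Bourgain and Lindenstrauss \cite{BL} and by Silberman and Venkatesh \cite{SV}, and \S3 follows their approach. The separation in Lemma \ref{count}(ii) is the simplest case of the simplex lemma for rational points on quadrics \cite{KS}. The wave packets in \S2 and \S4 are microlocalized vectors in the sense of Nelson and Venkatesh \cite{NV}. What we add is the treatment of many tubes at once. Proposition \ref{few} reaches the critical exponent in \eqref{tube} up to logarithms, and Proposition \ref{many} passes it.

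Several questions remain open. We have not proved \eqref{bound} or \eqref{moment} on the modular surface. There the separation in Lemma \ref{count}(ii) fails, the Eisenstein series are not covered by \eqref{ls}, and the cusp needs its own estimate. We also obtain no rate in \eqref{moment}, since none is provided by \cite{Li}. The restriction $q\le4$ comes from \eqref{biorth}, and it would be interesting to know whether $\|e_\la\|_q$ is bounded for some $q>4$.

Finally, our answer to the $L^1$ problem of \cite{HS2} applies only to Hecke--Maass eigenfunctions. The bound \eqref{bound} cannot hold for all log-quasimodes, because the first estimate in \eqref{1.2} is sharp for them. This does not rule out the weaker statement $\|\Phi_\la\|_1\approx\|\Phi_\la\|_2$. Is it true for all log-quasimodes on every compact hyperbolic surface?

\end{document}
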